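\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\I}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathscr D}
\newcommand{\ba}{\mathbf a}
\newcommand{\one}{\mathbf 1}

\title[Self-diffusion in a weakly coupled gas]{Computing the self-diffusion coefficient of a weakly coupled gas via a cavity equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

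\begin{document}

\begin{abstract}
In this paper we prove that Landau's kinetic theory gives the correct self-diffusion coefficient for a three-dimensional, weakly coupled gas with a weak Langevin thermostat. All particles interact with one another, and the thermostat may be negligible compared with the collisions. The limits are taken in the order required by the Green--Kubo formula: volume and time tend to infinity first, and the coupling tends to zero afterwards. We also obtain the Gaussian law of the displacement on arbitrarily long time scales. Both results follow from a closure estimate whose error involves only the velocity gradient of an observable, and which is therefore uniform in time and volume. We prove it by following the influence of one added particle along the true dynamics.
\end{abstract}

\maketitle

\section{Introduction}

The Langevin system
\begin{equation}\label{sde}
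dX_i=V_i\,dt,\qquad dV_i=\alpha\sum_{j\ne i}K(X_i-X_j)\,dt-\gamma V_i\,dt+\sqrt{2\gamma}\,dB_i,\qquad K=-\nabla W,
\end{equation}
where the $B_i$ are independent Brownian motions, describes a gas with coupling constant $\alpha$ in contact with a thermostat. We place it on the three-dimensional torus of side $L$, in equilibrium at unit temperature and unit activity. If space and time are rescaled by $\varepsilon=\alpha^2$, the potential becomes $\sqrt\varepsilon\,W(x/\varepsilon)$ and the density is about $\varepsilon^{-3}$. This is the classical weak-coupling scaling \cite{Spohn,BPS}. Collisions randomize a velocity in a time of order $\alpha^{-2}$, so we write $\gamma=\kappa\alpha^2$. The thermostat is negligible when $\kappa\to0$.

Our subject is the Green--Kubo integral of a tagged particle, labelled $0$:
\begin{equation}\label{GK}
D_{\alpha,L}(\lambda)=\int_0^\infty e^{-\lambda t}\,\E\big[(e\cdot V_0(t))(e\cdot V_0(0))\big]\,dt,\qquad |e|=1.
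\end{equation}
The self-diffusion coefficient is obtained by letting $L\to\infty$ and then $\lambda\to0$, with $\alpha$ fixed. Kinetic theory predicts its value for small $\alpha$ by replacing $V_0$ with the diffusion process of the linear Landau equation. That approximation concerns times of order $\alpha^{-2}$. The question is whether the correlations at all later times, when the particle has interacted with an ever larger part of the gas, change the answer.

Earlier work on the Landau equation is mostly concerned with kinetic times. For interacting particles there are consistency results at initial or intermediate times \cite{BPS,DSR}, and derivations in regimes very close to the Boltzmann--Grad scaling \cite{Cat,LB}. Bodineau and Le Bris \cite{BLB} treat a tagged particle in a gas whose particles do not interact with one another. The closest model to ours is that of Duerinckx and Le Bihan \cite{DLB}, who also add a velocity diffusion of collisional order. They derive the linear Landau equation from a truncated mean-field hierarchy, and they need a large dimension and a large $\kappa$ once three-particle correlations are kept.

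Diffusion beyond the kinetic time is known for a particle in a frozen random medium \cite{KR,BNP,LT} and for a tagged hard sphere \cite{BGS}, with an upper bound on time in terms of the small parameter. De Roeck and Fr\"ohlich \cite{DRF} reach infinite times for a quantum particle in a quasi-free medium. For lattice systems with noise, Bernardin et al.\ \cite{BHLLO} study the leading term of a formal expansion of the Green--Kubo conductivity in the coupling. To our knowledge, the small-coupling limit of the self-diffusion coefficient of \eqref{sde} has not been established, even for fixed $\kappa$.

We describe the argument informally. Let $\cL$ be the generator of \eqref{sde}, and let $u=(\lambda-\cL)^{-1}f$, where $f$ depends on the tagged particle only. The energy identity controls
\[
\I^2:=\E\sum_{j\ge0}|\nabla_{v_j}u|^2 .
\]
Let $U$ be the change in $u$ caused by adding a particle at $(x,v)$. If $\cL^+$ is the generator of the enlarged system, then $U$ solves the \emph{cavity equation}
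\begin{equation}\label{cavity}
(\lambda-\cL^+)U=\alpha Fu,\qquad Fu:=\sum_{j\ge0}K(x_j-x)\cdot\nabla_{v_j}u .
\end{equation}
So $U$ is an integral of $\alpha Fu$ along the path of the added particle. If this particle starts next to the tagged one, the beginning of the integral produces the Landau operator. At a later time $t$, its velocity must lie within a distance $r_t\approx t^{-1}+\alpha\sqrt t$ of a line determined by its position and by the tagged particle. Since $Fu$ does not depend on $v$, the times in $[t_1,T]$ should contribute at most
\begin{equation}\label{idea}
\alpha\Big(\int_{t_1}^Tr_t^2\,dt\Big)^{1/2}\I .
\end{equation}
This is $o(\alpha)\I$ for $1\ll t_1\le T\ll\alpha^{-1}$. No stability of individual trajectories is needed. Two further difficulties have to be overcome.

\subsubsection{Uniformity in time and volume}
As $\lambda\to0$ the energy identity gives no uniform bound on $u$ itself, and as $L\to\infty$ the gas contains arbitrarily dense clusters. We must therefore control $U$ by $\I$ alone, including its velocity average. Section \ref{sec3} does this by transporting the added particle freely over dyadic distances.

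\subsubsection{The critical dimension}
Stopping the integral at time $T$ leaves a terminal term. In three dimensions a line has zero capacity, and the natural estimate of this term loses a logarithm. A good choice of $T$ recovers exactly that logarithm. The remaining gain comes from the dissipation of a dual solution, together with a moment of order $p>2$ for velocity increments.

\subsection{List of main results}
Throughout, $W\ge0$ is smooth, radial, not identically zero and supported in the unit ball. Let $M$ be the standard Gaussian density on $\R^3$, and write $z=(x,v)$ and $dz=dx\,M(v)dv$. A configuration $Z=(z_0,\omega)$ consists of the tagged particle and a finite set $\omega$ of other particles. The system starts from the grand canonical Gibbs measure
\[
G(dZ)\propto\exp\Big(-\alpha\sum_{0\le i<j}W(x_i-x_j)\Big)\,dz_0\,\mathrm{Poi}(d\omega),
\]
where $\mathrm{Poi}$ is the Poisson law with intensity $dz$. We write $\langle f,g\rangle=\int fg\,dG$ and $\nabla_j=\nabla_{v_j}$. Standard facts about $G$ and $\cL$ are collected in Appendix \ref{app}.

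With $\widehat W(k)=\int e^{-ik\cdot x}W(x)dx$, the Landau matrix is
\[
A(v)=c_W\int\Big(\mathrm{Id}-\frac{w\otimes w}{|w|^2}\Big)\frac{M(v+w)}{|w|}\,dw,\qquad c_W=\frac1{8\pi}\int_0^\infty k^3\,\widehat W(k)^2\,dk .
\]
It is smooth with bounded derivatives, and $A(v)\ge c(1+|v|)^{-3}\mathrm{Id}$. Set $\mathscr L_\kappa=M^{-1}\operatorname{div}(M(\kappa+A)\nabla)$ and
\[
\sD(\kappa,\mu)=\sup_{\varphi\in C_c^\infty}\int\big(2e\cdot\nabla\varphi-\nabla\varphi\cdot(\kappa+A)\nabla\varphi-\mu\varphi^2\big)M\,dv .
\]
For $\mu>0$ this equals $\int(e\cdot v)\,(\mu-\mathscr L_\kappa)^{-1}(e\cdot v)\,M\,dv$. We have $0<\sD(\kappa,\mu)\le\int e\cdot A^{-1}e\,M<\infty$. The variational formula also shows that $\sD(\kappa,\mu)\to\sD(\kappa_0,0)$ as $(\kappa,\mu)\to(\kappa_0,0)$, for every $\kappa_0\ge0$. The number $\sD(0,0)$ is Landau's self-diffusion coefficient. We put
\[
\ell=\log(1/\alpha).
\]

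\subsubsection{The Green--Kubo formula}
\begin{theorem}\label{thm1}
There are constants $c_0,C,\alpha_0>0$, depending only on $W$, with the following property. Assume that
\begin{itemize}
\item $0<\alpha\le\alpha_0$ and $\ell^{-c_0}\le\kappa\le1$;
\item $0<\lambda\le\alpha^2$ and $L\ge1/\lambda$.
\end{itemize}
Then
\[
\big|\alpha^2D_{\alpha,L}(\lambda)-\sD(\kappa,\lambda/\alpha^2)\big|\le C\ell^{-c_0}.
\]
In particular, if $\kappa=\kappa(\alpha)\to0$ and $\kappa\ge\ell^{-c_0}$, then
\[
\lim_{\alpha\to0}\ \limsup_{\lambda\to0}\ \limsup_{L\to\infty}\ \big|\alpha^2D_{\alpha,L}(\lambda)-\sD(0,0)\big|=0 .
\]
(See Section \ref{sec7} for the proof.)
\end{theorem}

\subsubsection{Diffusion on arbitrarily long time scales}
\begin{theorem}\label{thm2}
Let $\alpha\to0$, and let $\kappa,t,L$ depend on $\alpha$ in such a way that
\begin{itemize}
\item $\ell^{-c_0}\le\kappa\le1$ and $\kappa\to\kappa_0\in[0,1]$;
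\item $L\ge t\ge\alpha^{-2}\ell$.
\end{itemize}
Then $\alpha t^{-1/2}\int_0^tV_0(s)ds$ converges in law, together with its covariance matrix, to a centered Gaussian vector with covariance $2\sD(\kappa_0,0)\,\mathrm{Id}$. (See Section \ref{sec7} for the proof.)
\end{theorem}

There is no restriction on how fast $t$ grows as $\alpha\to0$.

\subsubsection{The closure estimate}
Let $\cF=\sum_{j\ge1}K(x_0-x_j)$. Call a field $\ba(z_0)\in\mathbb C^3$ \emph{admissible} if $|\ba|\le1$, $|\nabla_v\ba|\le\alpha^{-2/3}$ and $|\nabla_x\ba|\le\alpha^{1/3}$.

\begin{theorem}\label{thm3}
There are $c_1,C>0$, depending only on $W$, such that the following holds for small $\alpha$. Assume
\begin{equation}\label{standing}
\ell^{-1/8}\le\kappa\le1,\qquad 0<\lambda\le\alpha^{2/3},\qquad L\ge\max(\alpha^{-2},\lambda^{-1}).
\end{equation}
Let $u=(\lambda-\cL)^{-1}f$ with $f=f(z_0)\in L^2(G)$. Then, for every admissible $\ba$,
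\[
\big|\langle\cF\cdot\ba,u\rangle-\alpha\langle A(v_0)\ba,\nabla_0u\rangle\big|\le C\alpha\,\ell^{-c_1}\I .
\]
(See Section \ref{sec6} for the proof.)
\end{theorem}

\subsection{A list of remarks}
\begin{remark}[The thermostat]
The energy identity alone gives $\alpha^2D_{\alpha,L}\le1/\kappa$, which diverges as $\kappa\to0$. The finite limit in Theorem \ref{thm1} is produced by the Hamiltonian collisions. The noise is nevertheless needed to bound $\I$, and we prove nothing about the deterministic system $\gamma=0$.
\end{remark}

\begin{remark}[Scope]
Theorem \ref{thm1} locates every limit point of \eqref{GK}. We do not prove that there is only one at fixed $\alpha$. Theorem \ref{thm2} concerns the displacement at one time and is not an invariance principle.
\end{remark}

\begin{remark}[Sources of the tools]
One-particle differences were used to estimate correlations in mean-field systems by Duerinckx \cite{Due}. Jabir, Talay and Toma\v sevi\'c \cite{JTT} compare a system with the one in which a few particles are decoupled, through a partial Girsanov transform. The role of phase mixing and of the hypoelliptic time scale, here $\alpha^{-2/3}$, is emphasized in \cite{DLB}. Lemma \ref{ghost} is a form of velocity averaging \cite{GLPS}. Lemma \ref{static} uses the birth-and-death dynamics studied in \cite{BCC}, and the resolvent approach to diffusion coefficients is presented in \cite{KLO}.
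\end{remark}

\section{The cavity equation}\label{sec2}

From now on \eqref{standing} holds, $\alpha$ is small, and $u$ is as in Theorem \ref{thm3}. Constants $C$ depend only on $W$. We write $P\lesssim Q$ for $P\le C\ell^CQ$. A quantity is \emph{negligible}, or $O(\alpha^\infty)$, if it is at most $C_m\alpha^m$ for every $m$, uniformly in $\kappa,\lambda,L$. The following scales are fixed throughout.

\begin{center}
\begin{tabular}{|c|c|}
\hline
$t_1=\alpha^{-0.01}$ & time allotted to the first collision\\ \hline
$T_0=\alpha^{-1/2}$ & time during which paths are nearly straight\\ \hline
$T_*=\alpha^{-0.71}$ & longest time for which an interacting pair is followed\\ \hline
$H=\alpha^{-3/4}$ & a distance the pair does not reach in time $T_*$\\ \hline
$\varsigma=\alpha^{0.26}$ & threshold for slow pairs\\ \hline
\end{tabular}
\end{center}

\subsection{Adding a particle}
For an added particle $z=(x,v)$, put
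\[
\mathsf c(Z,x)=\exp\Big(-\alpha\sum_{j\ge0}W(x-x_j)\Big),\qquad n(Z,x)=1+\#\{j\ge0:|x_j-x|\le2\}.
\]
Then $e^{-C\alpha n}\le\mathsf c\le1$. Let $G^0=G\otimes dz$ and $G^+=\mathsf c\,G^0$, and let $\|\cdot\|_+$ be the norm of $L^2(G^+)$. The finite measure $G^+$ is invariant for the enlarged system and symmetric under the exchange of $z_0$ and $z$.

Let $\PP$ and $\PP^+$ be the two-sided stationary path measures with marginals $G$ and $G^+$. For a functional $\Phi$ of two trajectories, \eqref{GNZ} gives
\begin{equation}\label{pathGNZ}
\E^+\Phi(\text{particle }0,\ \text{added particle})=\E\sum_{j\ge1}\Phi(\text{particle }0,\ \text{particle }j).
\end{equation}
If $Y$ is a function of $(Z,z)$, then $Y_t$ is its value at time $t$ under $\PP^+$, and $Y$ alone is its value at time $0$. We use the relative coordinates
\[
y=x-x_0,\qquad w=v-v_0,\qquad \hat y=y/|y|,\qquad r=|w-(w\cdot\hat y)\hat y| ,
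\]
and the indicator $\iota=\one\{|y|\le1,\ |w|\ge\varsigma\}$ of a fast encounter.

Set $u^+(Z,z)=u(z_0,\omega\cup\{z\})$ and $U=u^+-u$. Let $\Pi$ denote integration against $M(v)dv$, and let $S_v=\Delta_v-v\cdot\nabla_v$.

\begin{lemma}\label{basic}
The function $U$ solves \eqref{cavity}. It also solves
\begin{equation}\label{free}
(\lambda-\cL-v\cdot\nabla_x-\gamma S_v)U=\alpha g,\qquad g=\sum_{j\ge0}K(x_j-x)\cdot(\nabla_j-\nabla_v)u^+ .
\end{equation}
Moreover,
\[
\|U-\Pi U\|_++\|\nabla_vU\|_++\|g/n\|_++\|n^{-1/2}Fu\|_{L^2(G^0)}\le C\I .
\]
\end{lemma}

\begin{proof}
We have
\[
\cL^+=\cL+v\cdot\nabla_x+\gamma S_v+\alpha\sum_{j\ge0}K(x_j-x)\cdot(\nabla_j-\nabla_v).
\]
Both equations follow by subtracting $(\lambda-\cL)u=f$ from $(\lambda-\cL^+)u^+=f$.

By \eqref{GNZ}, $\|\nabla_vU\|_+^2=\E\sum_{j\ge1}|\nabla_ju|^2$. The Gaussian Poincar\'e inequality then bounds $U-\Pi U$. The bound on $Fu$ follows from $|Fu|^2\le Cn\sum_j\one_{|x_j-x|\le1}|\nabla_ju|^2$. In the same way,
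\[
|g/n|^2\le Cn^{-1}\sum_j\one_{|x_j-x|\le1}|\nabla_ju^+|^2+C|\nabla_vu^+|^2 .
\]
Apply \eqref{GNZ} to the right side. If particle $j$ has $m$ neighbours within distance one, then $n\ge m$ at each of them. So $|\nabla_ju|^2$ is counted with bounded total weight.
\end{proof}

Averaging Duhamel's formula for \eqref{cavity} over final times in $[T,2T]$ gives
\begin{equation}\label{duhamel}
U=\E^+\Big[\alpha\int_0^{2T}\big(1\wedge(2-t/T)\big)e^{-\lambda t}(Fu)_t\,dt+\frac1T\int_T^{2T}e^{-\lambda t}U_t\,dt\ \Big|\ Z,z\Big].
\end{equation}

\subsection{Regular paths}
Call a particle \emph{regular} if $|V(0)|\le\ell$ and
\[
|V(t)-V(s)|\le\alpha\ell^3(1+|t-s|)\qquad\text{for all }|s|,|t|\le T_* .
\]
Regularity around another time is defined by a shift. The tagged particle is regular outside an event of negligible probability. Indeed, by stationarity and \eqref{dom}, the integrals over $[-T_*,T_*]$ of $n\one_{n>\ell^2}$, evaluated at $X_0$, and of $|V_0|\one_{|V_0|>\ell}$ have negligible expectation. The Brownian increments have Gaussian tails.

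Let $\cG$ be the event that the tagged and the added particle are both regular. By \eqref{pathGNZ}, exchange symmetry and Cauchy--Schwarz,
\begin{equation}\label{good}
\PP^+(|y|\le\alpha^{-1},\ \cG^c)=O(\alpha^\infty).
\end{equation}
On $\cG$ the pair travels a distance at most $C\ell T_*\ll H\ll L$, so periodicity plays no role.

\begin{lemma}[Occupation estimate]\label{occ}
For $Y\ge0$ and $1\le\rho\le H$,
\begin{align}
\E^+\Big[|w|\,\iota\,\one_\cG\int_0^{T_*}Y_t\,dt\Big]&\le C\int Y\,dG^+,\label{occ1}\\
\E^+\Big[|w|\,\one_{|y|\le\rho}\one_\cG\int_0^{2T_0}Y_t\,dt\Big]&\lesssim\rho\int Y\,dG^+ .\label{occ2}
\end{align}
\end{lemma}

\begin{proof}
By stationarity, the left side of \eqref{occ1} equals $\E^+[Y\int_{-T_*}^0|w_s|\iota_s\one_{\cG_s}ds]$, where $\cG_s$ is the shifted event. Suppose the integrand is nonzero at some time $s_0$. Then $|w_s-w_{s_0}|\lesssim\alpha^{0.29}\ll|w_{s_0}|$ on $[-T_*,0]$. The component of $y_s$ along $w_{s_0}$ therefore increases at a rate comparable to $|w_s|$, and the time integral is at most $C$.

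For \eqref{occ2} the variation of $w_s$ is $\lesssim1/T_0$. If $|w_{s_0}|$ is at least twice this variation, the same argument bounds the time integral by $C\rho$. Otherwise the integral is $\lesssim1$.
\end{proof}

Since $r_t\le|w_t-y_t/t|$, on $\cG\cap\{|y|\le H\}$ we have
\begin{equation}\label{cone}
r_t\le\frac{|y|}t+\frac1t\int_0^t|w_t-w_s|\,ds,\qquad 0<t\le T_* .
\end{equation}
For fixed $(Z,x,w\cdot\hat y)$, the variable $r$ is the norm of a planar Gaussian vector with unit covariance. Let $\cS$ be any set determined by $(Z,x,w\cdot\hat y)$, and let $0<\sigma\le\sigma'\le1$. Lemma \ref{disc} gives
\begin{equation}\label{hardy}
\int_{\cS\cap\{r\le\sigma\}}|Y|^2dG^+\le C\sigma^2\int_\cS\Big[\log\frac{2\sigma'}\sigma\,\big(|\nabla_vY|^2+|Y|^2\big)+\frac{|Y|^2}{\sigma'^2}\Big]dG^+ .
\end{equation}

\section{Bounds that are uniform in time and volume}\label{sec3}

Dense clusters will be handled in the uniformly local norm
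\[
\|Y\|_\sharp=\sup_b\Big(\int_{|y-b|\le1}|Y|^{3/2}dG^+\Big)^{2/3}.
\]

\begin{lemma}\label{ghost}
We have $\|U\|_\sharp\le C\I$. There is a function $U'$, independent of $v$, such that $\|U'\|_\sharp=O(\alpha^\infty)\I$ and $\tilde U:=\one_{|y|\le H}(U-U')$ satisfies
\[
\|\tilde U\|_++\|\nabla_v\tilde U\|_+\le C\I .
\]
\end{lemma}

\begin{proof}
In view of Lemma \ref{basic}, only $\Pi U$ has to be estimated.

Step 1. We derive a formula for $\Pi U$. Let $Q_t$ and $Q_t^0$ be the contraction semigroups on $L^2(G^0)$ generated by $\cL+v\cdot\nabla_x+\gamma S_v-\lambda$ and by $\cL+v\cdot\nabla_x-\lambda$. Under both of them the added particle moves independently of the gas. Put $H_k=2^kH$, $B_1=\Pi Q_H\Pi$ and $B_{k+1}=B_kQ^0_{H_k}\Pi$. The norm of $B_k$ tends to zero because $\lambda>0$. Iterating Duhamel's formula for \eqref{free}, we obtain
\begin{equation}\label{legs}
\begin{aligned}
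\Pi U={}&\Pi Q_H(U-\Pi U)+\alpha\int_0^H\Pi Q_sg\,ds\\
&+\sum_{k\ge1}B_k\Big(Q^0_{H_k}(U-\Pi U)+\int_0^{H_k}Q_s^0(\alpha g+\gamma S_vU)\,ds\Big).
\end{aligned}
\end{equation}
With $t=H_k-H+s\ge H_k/2$, we have
\[
B_kQ_s^0\varphi(Z,x)=e^{-\lambda t}\,\E\Big[\int\Gamma_k(x'-sv'-x)\,\varphi(Z_t,z')\,dz'\ \Big|\ Z\Big].
\]
Here $\Gamma_k$ is a periodized Gaussian density. Its variance is comparable to $H_k^2$, because $\gamma H\le1$. For $\varphi=S_vU$ we integrate by parts in $v'$, which replaces the integrand by $s\nabla\Gamma_k\cdot\nabla_vU$. Note that
\begin{equation}\label{gauss}
\|\Gamma_k\|_2+H_k\|\nabla\Gamma_k\|_2\le C(H_k\wedge L)^{-3/2}.
\end{equation}

Thus \eqref{legs} is linear in the three functions $U-\Pi U$, $\nabla_vU$ and $g$. Split each of them according to whether $n\le\ell^2$ or $n>\ell^2$. Define $U'$ as the total contribution of the parts with $n>\ell^2$.

Step 2. We treat the parts with $n\le\ell^2$, where $\mathsf c\ge1/2$. Their norms in $L^2(G^0)$ are at most $C\I$, $C\I$ and $C\ell^2\I$ respectively. Since $\alpha\ell^2H\le1$, they contribute a function of norm at most $C\I$ to the first line of \eqref{legs}. By \eqref{gauss}, the supremum over $x$ of their contribution to the second line has $L^2(G)$ norm at most
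\begin{equation}\label{sumlegs}
C\I\sum_{k\ge1}e^{-\lambda H_k/2}(H_k\wedge L)^{-3/2}(1+\alpha\ell^2H_k)\le CH^{-3/2}\I .
\end{equation}
For the terms with $H_k>L$ we used $\lambda L\ge1$. Hence $\Pi U-U'$ has $L^2(G^+)$ norm at most $C\I$ on every set $\{|y-b|\le H\}$.

Step 3. We estimate $U'$. Each remaining part is bounded by $\mathsf w\varphi$, where
\[
\mathsf w=ne^{C\alpha n}\one_{n>\ell^2},\qquad \|\varphi\|_{L^2(G^0)}\le C\I .
\]
We claim that
\[
\mathfrak m:=\sup_{t,b}\|\mathsf w(Z_t,X_0(0)+b)\|_{L^6(\PP)}=O(\alpha^\infty).
\]
Write the sixth moment, by \eqref{palm}, as a sum over the particles of the untagged gas that start in the unit cube. For each of them, $n-1$ is at most the number of particles within distance $4$ of $b$ at time $t$. Cauchy--Schwarz, stationarity and \eqref{dom} prove the claim.

Evaluate the second line of \eqref{legs} at $x=x_0+b$. Apply Cauchy--Schwarz in $z'$, then H\"older's inequality with $\frac23=\frac16+\frac12$, then Minkowski's inequality. The resulting $L^{3/2}(G)$ bound is $C\mathfrak m$ times the left side of \eqref{sumlegs}.

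For the first line, Jensen's inequality gives
\[
\int_{|y-b|\le1}|\Pi Q_s(\mathsf w\varphi)|^{3/2}dG^0\le\E\int q\,(\mathsf w\varphi)^{3/2}(Z_s,z')\,dz'\le C(\mathfrak m\I)^{3/2}.
\]
Here $q$ is the density, with respect to $dz'$, of the independent particle started from $\one_{|y-b|\le1}dz$. It is a deterministic function of $(x'-X_0(0),v')$ with $q\le1$ and $\int q\,dz'\le C$. The last step is H\"older's inequality with exponents $4$ and $4/3$.
\end{proof}

We can now discard rare events. Let $\rho\le\alpha^{-0.1}$ and $0\le t\le T_*$. The function $(1+|y|)^{-3}Y$ has $L^{3/2}(G^+)$ norm at most $C\|Y\|_\sharp$. On $\{|y|\le\rho\}$, each moment of $|y_t|$ is bounded by a power of $\alpha^{-1}$. H\"older's inequality and stationarity give, for any event $E$,
\begin{equation}\label{rare}
\E^+\big[\one_{|y|\le\rho}\one_E|Y_t|\big]\le\alpha^{-C}\,\PP^+(|y|\le\rho,\ E)^{1/6}\,\|Y\|_\sharp .
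\end{equation}
Put $\tilde F=\one_{n\le\ell^2}Fu$, which does not depend on $v$. By Lemma \ref{basic} and \eqref{dom},
\[
\|\tilde F\|_+\le C\ell\,\I,\qquad \|Fu\|_\sharp\le C\I,\qquad \|Fu-\tilde F\|_\sharp=O(\alpha^\infty)\I .
\]
Therefore
\begin{equation}\label{reduce}
\E^+\Big[\one_{|y|\le\rho}\big(|U_t-\one_\cG\tilde U_t|+|(Fu)_t-\one_\cG\tilde F_t|\big)\Big]=O(\alpha^\infty)\I .
\end{equation}

\begin{lemma}\label{short}
For $1\le\rho\le\alpha^{-0.1}$,
\[
\int_{|y|\le\rho}|U|\,dG^+\lesssim\rho^3\alpha^{3/4}\I,\qquad\int_{|y|\le1,\,|w|\le\varsigma}|U|\,dG^+\lesssim\alpha^{1.01}\I .
\]
\end{lemma}

\begin{proof}
Let $E$ be either domain of integration, with $\rho=1$ in the second case. Use \eqref{duhamel} with $T=T_0$, and then \eqref{reduce}. On $\cG$, \eqref{cone} gives $r_t\le\sigma:=C\ell^3\rho/T_0$ for $t\in[T_0,2T_0]$. Apply Cauchy--Schwarz with the weights $|w|^{\mp1}$, followed by \eqref{occ2}:
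\[
\int_E|U|\,dG^+\lesssim\Big(\rho\int_E\frac{dG^+}{|w|}\Big)^{1/2}\Big(\alpha T_0^{1/2}\|\tilde F\|_++T_0^{-1/2}\|\one_{r\le\sigma}\tilde U\|_+\Big)+O(\alpha^\infty)\I .
\]
By \eqref{hardy} with $\sigma'=1$, the second bracket is $\lesssim\rho\alpha^{3/4}\I$. The first factor is at most $C\rho^2$ in the first case and $C\varsigma$ in the second.
\end{proof}

\section{A single collision}\label{sec4}

Define
\[
\vartheta_T=\sup_{0\le t\le T}\|V_0(t)-V_0(0)\|_{L^2(\PP)},\qquad\cT(T)=\frac1T\,\E^+\Big[\iota\int_T^{2T}|U_t|\,dt\Big].
\]

\begin{proposition}\label{collision}
For admissible $\ba$ and $t_1\le T\le T_*/2$,
\[
\big|\langle\cF\cdot\ba,u\rangle-\alpha\langle A\ba,\nabla_0u\rangle\big|\le\alpha\ell^C\big(\alpha^{0.001}+T^{1/2}\vartheta_{2T}^{3/5}\big)\I+Ce^{-\lambda T}\cT(T).
\]
\end{proposition}

\begin{proof}
Step 1. We reduce to fast encounters. Use Lemma \ref{short} on $\{|y|\le\ell^2\}$ and the bound on $\|U\|_\sharp$ outside. This gives $\int e^{-|y|}|U|dG^+\lesssim\alpha^{3/4}\I$. Put $h=\iota\,K(-y)\cdot\ba$. Lemma \ref{static} and the second bound of Lemma \ref{short} yield
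\[
\Big|\langle\cF\cdot\ba,u\rangle-\int hU\,dG^+\Big|\lesssim\alpha^{1.01}\I .
\]
Now insert \eqref{duhamel}. Its last term contributes at most $Ce^{-\lambda T}\cT(T)$. We split the other term at time $t_1$.

Step 2. We prove a version of \eqref{idea}. The function $\tilde F$ does not depend on $v$, and $\Pi(r^{-6/5})\le C$. Hence $\|r^{-3/5}\tilde F\|_+\lesssim\I$. By Cauchy--Schwarz and \eqref{occ1},
\[
\E^+\Big[\iota\one_\cG\int_{t_1}^{2T}|\tilde F_t|dt\Big]\lesssim\I\,\Big(\int_{t_1}^{2T}\E^+\big[\iota|w|^{-1}\one_\cG\,r_t^{6/5}\big]dt\Big)^{1/2}.
\]
The random variable $\sum_{j\ge1}\one_{|x_j-x_0|\le1}|v_j-v_0|^{-1}$ is bounded in $L^{5/2}(G)$, since $|w|^{-5/2}$ is locally integrable. Use \eqref{cone}, exchange symmetry, \eqref{pathGNZ} and H\"older's inequality with exponents $5/2$ and $5/3$. They bound the last expectation by $C(t^{-6/5}+\vartheta_{2T}^{6/5})$. Together with \eqref{reduce}, this shows that the times $t\ge t_1$ contribute
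\[
\lesssim\alpha\big(t_1^{-1/10}+T^{1/2}\vartheta_{2T}^{3/5}\big)\I .
\]

Step 3. For $t\le t_1$ we replace the motion of the pair by free motion. Let $\rho_1=4\ell t_1$ and
\[
h^{[t]}=K(tw-y)\cdot\ba\,\one_{|w|\le3\ell},
\]
which is supported in $\{|y|\le\rho_1\}$. We compare $h$ at time $0$ with $h^{[t]}$ at time $t$. Both vanish unless $|y|\le1$ or $|y_t|\le\rho_1$. In the first case we may assume that the pair is regular around time $0$, by \eqref{rare}. In the second we may assume that it is regular around time $t$, by \eqref{good} and H\"older's inequality. In both cases we then have $|y_t|\le\rho_1$, and admissibility gives
\[
|h-h^{[t]}_t|\lesssim t_1^2\alpha^{1/3}+\one_{|w_t|\le2\varsigma}.
\]
We also have $1-\mathsf c\le C\alpha n$ and $\int_{|y|\le\rho_1}n|Fu|dG^0\le C\rho_1^3\I$. Since $\varsigma^3\le\alpha^{1/3}$, it follows that
\[
\Big|e^{-\lambda t}\,\E^+[h\,(Fu)_t]-\int h^{[t]}Fu\,dG^0\Big|\lesssim t_1^5\alpha^{1/3}\I .
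\]

Step 4. We identify the main term. Integrating out the added particle,
\[
\int h^{[t]}Fu\,dG^0=\E\sum_{j\ge0}\Phi_t(x_j-x_0,z_0)\cdot\nabla_ju,\qquad\Phi_t(b,z_0)=\int K(b-y)\,h^{[t]}\,dz .
\]
The field $\Phi_t$ is bounded and vanishes for $|b|>\rho_1+1$. By \eqref{GNZ} and Gaussian integration by parts, the terms $j\ge1$ add up to $\int\Phi_t(y,z_0)\cdot v\;U\,dG^+$. The region $|v|>\ell$ is negligible, so Lemma \ref{short} shows that this is $\lesssim t_1^3\alpha^{3/4}\I$.

In the term $j=0$ the cutoff $|w|\le3\ell$ can be removed, with $y$ ranging over $\R^3$, at a negligible cost. By Plancherel's theorem this term becomes $\langle C_t(v_0)\ba,\nabla_0u\rangle$, where
\[
C_t(v_0)=\frac1{(2\pi)^3}\iint k\otimes k\,\widehat W(k)^2\cos\big(tk\cdot(v-v_0)\big)M(v)\,dv\,dk .
\]
The $v$ integral equals $\cos(tk\cdot v_0)e^{-t^2|k|^2/2}$, so $|C_t|\le C(1+t)^{-5}$. The identity $\int_0^\infty\cos(tk\cdot w)dt=\pi\delta(k\cdot w)$ gives $\int_0^\infty C_t\,dt=A$. Thus the times $t\le t_1$ contribute $\alpha\langle A\ba,\nabla_0u\rangle$, with an error $\lesssim\alpha(t_1^6\alpha^{1/3}+t_1^{-4})\I$.
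\end{proof}

\section{Moments of the velocity increments}\label{sec5}

When $\lambda T$ is large, the terminal term in Proposition \ref{collision} disappears. We use this to control velocity increments over intermediate times. In this section and the next,
\[
\alpha^{-2/3}\le T\le\alpha^{-0.7},\qquad\theta=\alpha\sqrt T,\qquad\delta=\tfrac1{2000},\qquad p=2+\tfrac\delta2 .
\]

\begin{proposition}\label{moment}
For $0\le t\le3T$ we have $\|V_0(t)-V_0(0)\|_{L^p(\PP)}\le C\theta$.
\end{proposition}

\begin{proof}
Let $\xi$ be the increment of $V_0$ over an independent exponential time of mean $T$. Write an increment over $[0,t]$, $t\le T$, as the difference of the increments over $[0,s]$ and $[t,s]$, and average over $s\in[T,2T]$. Stationarity and the triangle inequality then give
\begin{equation}\label{subadd}
\|V_0(t)-V_0(0)\|_{p'}\le C(1+t/T)\|\xi\|_{p'},\qquad t\ge0,\quad p'\in\{2,p\}.
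\end{equation}
So it suffices to estimate $\xi$. Define the finite number $\beta$ by $\|\xi\|_2=\beta\theta$. By regularity, $|\xi|\le\alpha^{1/4}$ outside an event whose contribution to any fixed moment is negligible.

Step 1. Let $1\le|\eta|\le1/\theta$, and put $q=\theta|\eta|$ and $\phi=e^{i\eta\cdot v_0}$. In this proof we take $\lambda=1/T$ and $u=\lambda(\lambda-\cL)^{-1}\phi$, so that \eqref{standing} holds. Set
\[
m=\E[1-\cos(\eta\cdot\xi)]=1-\operatorname{Re}\langle\bar\phi,u\rangle .
\]
The energy identity \eqref{energy} can be rewritten as $\lambda\|u-\phi\|_2^2+\gamma\I^2=\lambda m$. Hence $\|u-\phi\|_2\le\sqrt m$ and $\I\lesssim\sqrt m/\theta$.

The field $\nabla\bar\phi/|\eta|$ is admissible. Apply Proposition \ref{collision} with $\ell^2T$ in place of $T$. The terminal term is $O(\alpha^\infty)\I$, by \eqref{rare} and the factor $e^{-\ell^2}$. By \eqref{subadd},
\[
(\ell^2T)^{1/2}\vartheta_{2\ell^2T}^{3/5}\lesssim\alpha^{-0.35}(\alpha^{0.65}\beta)^{3/5}=\alpha^{0.04}\beta^{3/5}.
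\]
The weak equation \eqref{weak} with $\psi=\bar\phi$ therefore gives
\[
\big|m-\theta^2\operatorname{Re}\langle(\kappa+A)\nabla\bar\phi,\nabla_0u\rangle\big|\le\epsilon q\sqrt m,\qquad\epsilon=\alpha^\delta(1+\beta^{3/5}).
\]
After an integration by parts in $v_0$, replacing $u$ by $\phi$ changes the pairing by at most $C|\eta|^2\sqrt m$. Define $\bar a$ by $\int(\kappa+A)M\,dv=\bar a\,\mathrm{Id}$. We obtain
\begin{equation}\label{char}
|m-\bar aq^2|\le Cq^2\sqrt m+\epsilon q\sqrt m .
\end{equation}

Step 2. Since $m\le2$, \eqref{char} implies $m\le Cq^2(1+\epsilon^2)$. Apply this to the three coordinate vectors $\eta$, and use $s^2\le2(1-\cos s)+s^4$. The result is
\[
\beta^2\le C(1+\alpha^{2\delta}\beta^{6/5})+C\alpha^{1/2}\beta^2 .
\]
Hence $\beta\le C$, and \eqref{char} improves to $m=q^2(\bar a+O(q+\alpha^\delta))$. Taking $|\eta|=1$ once more, we find $\E(e\cdot\xi)^2=\theta^2(\bar a+O(\alpha^\delta))$ for every unit vector $e$.

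Step 3. The function $s^2-2(1-\cos s)$ is nonnegative, and it is at least $s^2/2$ for $|s|\ge3$. Choose $\eta=qe/\theta$ and subtract the two expansions of Step 2:
\[
\E\big[(e\cdot\xi)^2;\ |e\cdot\xi|\ge3\theta/q\big]\le C\theta^2(q+\alpha^\delta)\le C\theta^2q^\delta,\qquad\theta\le q\le1 .
\]
Summing over dyadic $q$ gives $\E|e\cdot\xi|^p\le C\theta^p$, because the range $|\xi|\ge1$ is negligible.
\end{proof}

The same bound is needed for a pair that has just met, with the singular weight $|w|^{-1}$. We cannot afford a logarithmic loss here.

\begin{lemma}\label{pair}
We have
\[
\frac1T\,\E^+\Big[\iota|w|^{-1}\one_\cG\int_T^{2T}r_t^p\,dt\Big]\le C\theta^p .
\]
\end{lemma}

\begin{proof}
Let $\Xi_{T'}=T^{-2}\iint_{[0,T']^2}|V_0(t)-V_0(s)|^p\,ds\,dt$. Let $y^j,w^j$ be the coordinates of particle $j$ relative to the tagged particle, and set
\[
\mathfrak n=\sum_{j\ge1}\one\{|y^j|\le1,\ |w^j|\in J\}\,|w^j|^{-1}.
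\]
By \eqref{cone}, the bound $1/T\le\theta$, exchange symmetry and \eqref{pathGNZ}, it suffices to prove $\E[\mathfrak n\,\Xi_{2T}]\le C\theta^p$ for the two ranges $J$ below. To each range we attach a time $\tau\le T$:
\[
J=[\alpha^{0.1},\infty),\ \ \tau=\alpha^{-0.4};\qquad\qquad J=[\varsigma,\alpha^{0.1}],\ \ \tau=\alpha^{-0.53}.
\]
By stationarity,
\begin{equation}\label{timeav}
\E[\mathfrak n\,\Xi_{2T}]\le\E\Big[\Xi_{3T}\,\frac1\tau\int_0^\tau\mathfrak n(Z_s)\,ds\Big].
\end{equation}

By \eqref{good} and H\"older's inequality, at a negligible cost we may count particle $j$ at time $s$ only if $0$ and $j$ are both regular around $s$. Such a particle contributes at most $C|w^j(0)|^{-2}$ to the time integral. Its initial relative speed is within a factor $2$ of $J$. Moreover the segment $y^j(0)+[0,\tau]\,w^j(0)$ meets the ball of radius $\rho=C(1+\alpha\ell^3\tau^2)$.

The time integral is thus bounded by a sum $\sum_j\varphi(z_0,z_j)$ over the initial configuration. In both ranges,
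\[
\sup\varphi\le C\alpha^{0.01}\tau,\qquad\int\varphi\,dz\le C\int_{|w|\le2\sup J}\frac{\rho^3+\rho^2\tau|w|}{|w|^2}\,M(v)dv\le C\tau .
\]
Here we used that $\rho\le C$ in the first range and $\rho\lesssim\alpha^{-0.06}$ in the second. Apply \eqref{dom} to $\varphi/(\alpha^{0.01}\tau)$. For a large constant $C'$, the sum exceeds $C'\tau$ with probability at most $\exp(-\alpha^{-0.01})$. So \eqref{timeav} is at most $C\,\E\,\Xi_{3T}+O(\alpha^\infty)$, and Proposition \ref{moment} concludes the proof.
\end{proof}

\section{The terminal term, proof of Theorem \ref{thm3}}\label{sec6}

\begin{proof}
We return to the general $\lambda$ and $u$ of Theorem \ref{thm3}. By Proposition \ref{moment}, $T^{1/2}\vartheta_{2T}^{3/5}\le C\alpha^{0.04}$ for all $T\in[\alpha^{-2/3},\alpha^{-0.7}]$. In view of Proposition \ref{collision}, it suffices to find one such $T$ with
\begin{equation}\label{goal}
\cT(T)\le C\alpha\,\ell^{-c_1}\I,\qquad c_1=(p-2)/16 .
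\end{equation}
By \eqref{reduce} we may replace $U_t$ by $\one_\cG\tilde U_t$ in $\cT(T)$.

Step 1. We introduce a dual solution. Let $\lambda_*=\alpha^{0.7}$ and $\Psi=(\lambda_*-(\cL^+)^*)^{-1}\iota$, the adjoint being taken in $L^2(G^+)$. Then $0\le\Psi\le1/\lambda_*$ and
\begin{equation}\label{dual}
\int\Psi Y\,dG^+=\E^+\Big[\iota\int_0^\infty e^{-\lambda_*t}Y_t\,dt\Big].
\end{equation}
If $|Y|\le1/\lambda_*$, the times $t>T_*$ and the event $\cG^c$ contribute negligibly. A fast regular pair spends a time at most $C/|w|$ in $\{|y|\le1\}$ before $T_*$. So the energy identity for $\Psi$ gives
\begin{equation}\label{psienergy}
\gamma\|\nabla_v\Psi\|_+^2\le\int\Psi\,\iota\,dG^+\le C .
\end{equation}

Step 2. We choose $T$. Define the shells
\[
\cS_T=\big\{T/2\le|y|/(w\cdot\hat y)\le4T\big\}.
\]
On $\cG\cap\{\iota=1\}$ we have $w_t=w+o(|w|)$ and $y_t=tw+o(t|w|)+O(1)$ for $t\le T_*$. Also $T|w|\gg1$. Hence the pair lies in $\cS_T$ throughout $[T,2T]$, and outside $\cS_T$ throughout $[8T,T_*]$.

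Take $Y=\one_{\cS_T}\Psi$ in \eqref{dual}. Cauchy--Schwarz and \eqref{occ1} give $\|Y\|_+^2\le C\sqrt T\,\|Y\|_++O(\alpha^\infty)$. That is,
\begin{equation}\label{psimass}
\int_{\cS_T}\Psi^2dG^+\le CT .
\end{equation}
The interval $[\alpha^{-2/3},\alpha^{-0.7}]$ contains at least $\ell/C$ powers of $16$, and their shells are disjoint. By Lemma \ref{ghost} and \eqref{psienergy}, one of them satisfies both
\begin{equation}\label{pigeon}
\int_{\cS_T}\big(|\tilde U|^2+|\nabla_v\tilde U|^2\big)dG^+\le\frac{C\I^2}\ell,\qquad\int_{\cS_T}|\nabla_v\Psi|^2dG^+\le\frac C{\gamma\ell}.
\end{equation}
Fix this $T$. The factor $1/\ell$ cancels the logarithm in \eqref{hardy} with $\sigma'=1$, and so
\begin{equation}\label{nolog}
\|\one_{\cS_T\cap\{r\le\sigma\}}\tilde U\|_+\le C\sigma\I\qquad\text{for all }\sigma\ge\alpha .
\end{equation}

Step 3. Put $\Lambda=\ell^{1/8}$, and consider the region $r_t>\Lambda\theta$. Let $\sigma=2^m\Lambda\theta$ with $m\ge0$. By Cauchy--Schwarz, Lemma \ref{pair}, \eqref{occ1} and \eqref{nolog},
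\[
\frac1T\,\E^+\Big[\iota\one_\cG\int_T^{2T}\one_{\sigma<r_t\le2\sigma}|\tilde U_t|\,dt\Big]\le\frac CT\Big(\frac{T\theta^p}{\sigma^p}\Big)^{1/2}\sigma\I=C\alpha\Big(\frac\theta\sigma\Big)^{p/2-1}\I .
\]
The sum over $m$ is at most $C\alpha\ell^{-c_1}\I$.

Step 4. Consider the region $E=\cS_T\cap\{r\le\Lambda\theta\}$. Apply \eqref{hardy} to $\Psi$ with $\sigma=\Lambda\theta$ and $\sigma'=\ell\theta$. By \eqref{psimass}, \eqref{pigeon} and $\theta^2/\gamma=T/\kappa$,
\[
\|\one_E\Psi\|_+^2\le C\Lambda^2T\Big(\frac{\log\ell}{\kappa\ell}+\frac1{\ell^2}\Big).
\]
Since $\lambda_*T\le1$, \eqref{dual} and \eqref{nolog} bound the contribution of $E$ to $\cT(T)$ by
\[
\frac CT\,\|\one_E\Psi\|_+\|\one_E\tilde U\|_+\le C\alpha\Lambda^2\Big(\frac{\log\ell}{\kappa\ell}\Big)^{1/2}\I\le C\alpha\,\ell^{-1/8}\I .
\]
The last inequality uses $\kappa\ge\ell^{-1/8}$. This proves \eqref{goal}.
\end{proof}

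\section{The diffusion coefficient, proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec7}

Write $v^e=e\cdot v$, $\mu=\lambda/\alpha^2\in(0,1]$ and $R=\ell^{c_0}$, so that $1/\kappa\le R$. The constant $c_0\le1/8$ is chosen below.

We first construct a test function. Let $\chi=(\mu-\mathscr L_\kappa)^{-1}v^e$, which is odd in $v^e$. We have $\operatorname{div}A=-Av$, and by isotropy $Av=a_\parallel v$ with $a_\parallel\ge0$. Thus $-\mathscr L_\kappa v^e=(\kappa+2a_\parallel)v^e$. The weak maximum principle on the half-space $\{v^e>0\}$ gives $|\chi|\le|v|/\kappa$. By interior elliptic estimates, $\nabla\chi$ and $\nabla^2\chi$ are then bounded by $C((1+|v|)/\kappa)^C$.

Let $\psi$ be $\chi$ times a smooth radial cutoff that equals $1$ on $\{|v|\le R\}$ and $0$ on $\{|v|\ge2R\}$. Then $\psi$ is odd, $\|\psi\|_{C^2}\le CR^C$, and
\[
\|(\mu-\mathscr L_\kappa)\psi-v^e\|_{L^2(M)}+\Big|\int v^e\psi\,M-\sD(\kappa,\mu)\Big|\le Ce^{-R^2/5}.
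\]

Let $k\in(2\pi/L)\mathbb Z^3$ with $|k|\le\alpha^{1/3}$, and put $\mathsf e_k=e^{-ik\cdot x_0}$. Test \eqref{weak} with $\mathsf e_k\psi(v_0)$, and apply Theorem \ref{thm3} to $\ba=\mathsf e_k\nabla\psi/(CR^C)$. The residual $(\mu-\mathscr L_\kappa)\psi-v^e$ has mean zero. By the Gaussian Poincar\'e inequality in $v_0$, its pairing with $\mathsf e_ku$ is at most $Ce^{-R^2/5}\I$. If $c_0$ is small enough, we obtain
\begin{equation}\label{flux}
\langle\mathsf e_k\psi,f\rangle=\alpha^2\langle\mathsf e_kv_0^e,u\rangle-i\langle\mathsf e_k(k\cdot v_0)\psi,u\rangle+O(\alpha^2R^{-3}\I).
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}
\begin{proof}
Take $k=0$ and $f=\alpha^2v_0^e$, so that $\mathfrak D:=\langle v_0^e,u\rangle=\alpha^2D_{\alpha,L}(\lambda)$. By \eqref{energy}, $\I^2\le\mathfrak D/\kappa\le R\mathfrak D$. Hence \eqref{flux} gives
\[
|\mathfrak D-\sD(\kappa,\mu)|\le CR^{-2}(1+\sqrt{\mathfrak D}).
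\]
Since $\sD$ is bounded, so is $\mathfrak D$, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
\begin{proof}
Let $D=\sD(\kappa_0,0)$ and $\mathcal X(\sigma)=\alpha t^{-1/2}\int_0^{\sigma t}V_0$. For fixed $s\ge1$ and small $\alpha$, the value $\lambda=s/t$ satisfies $\lambda\le\alpha^2$ and $L\ge1/\lambda$.

Step 1. We compute the covariance. Take the spectral measure of $e\cdot V_0$, push it forward by multiplication by $t$, and multiply it by $\alpha^2t$. Call the resulting even measure $\nu$. Theorem \ref{thm1} gives
\begin{equation}\label{poisson}
\int\frac s{s^2+\varpi^2}\,\nu(d\varpi)=\alpha^2D_{\alpha,L}(s/t)\longrightarrow D,\qquad s\ge1 .
\end{equation}
The functions $(1+\varpi^2)/(s^2+\varpi^2)$, $s\ge1$, span a dense subspace of the even continuous functions on $[-\infty,\infty]$. Indeed, differentiation in $s^2$ at $s=1$ produces all powers of $(1+\varpi^2)^{-1}$. Hence $(1+\varpi^2)^{-1}\nu$ converges weakly to $D\,d\varpi/(\pi(1+\varpi^2))$, and
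\[
\E(e\cdot\mathcal X(\sigma))^2=\int\frac{2(1-\cos\sigma\varpi)}{\varpi^2}\,\nu(d\varpi)\longrightarrow2D\sigma .
\]
Taking $s=1/\sigma_0$ in \eqref{poisson}, with $\sigma_0\le1$, we also obtain
\begin{equation}\label{equi}
\limsup_{\alpha\to0}\ \sup_{\sigma\le\sigma_0}\E|\mathcal X(\sigma)|^2\le C\sigma_0 .
\end{equation}

Step 2. We compute the characteristic function. Fix $\zeta\in\R^3\setminus\{0\}$. Since $1/L\le1/t\ll\alpha t^{-1/2}$, we can choose $k\in(2\pi/L)\mathbb Z^3$ with $\zeta_\alpha:=\sqrt t\,k/\alpha\to\zeta$. Take $e=k/|k|$, $\lambda=s/t$ and $f=\lambda e^{ik\cdot x_0}$. Then $\mu\le s/\ell$, $\I^2\le R\mu$, and
\[
\varphi:=\langle\mathsf e_k,u\rangle=\int_0^\infty se^{-s\sigma}\,\E\,e^{i\zeta_\alpha\cdot\mathcal X(\sigma)}\,d\sigma .
\]
Testing \eqref{weak} with $\mathsf e_k$ gives $\lambda=\lambda\varphi-i|k|\langle\mathsf e_kv_0^e,u\rangle$. The left side of \eqref{flux} vanishes because $\psi$ is odd. By the Gaussian Poincar\'e inequality,
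\[
\langle\mathsf e_kv_0^e\psi,u\rangle=\varphi\int v^e\psi\,M+O(R^C\I)=D\varphi+o(1),
\]
provided $c_0$ is so small that $R^{C+1}\ell^{-1/2}\to0$. Finally $|k|R^{-3}\I=o(\lambda)$. Combining these relations,
\[
\lambda=\lambda\varphi+\alpha^{-2}|k|^2D\varphi+o(\lambda),\qquad\text{so that}\qquad\varphi\to\frac s{s+D|\zeta|^2}.
\]

By \eqref{equi} and stationarity, the functions $\sigma\mapsto\E e^{i\zeta_\alpha\cdot\mathcal X(\sigma)}$ are asymptotically equicontinuous. By uniqueness of Laplace transforms, their only limit point is $e^{-D|\zeta|^2\sigma}$. Since $\mathcal X(1)$ is bounded in $L^2$, we may replace $\zeta_\alpha$ by $\zeta$ at $\sigma=1$. L\'evy's continuity theorem completes the proof.
\end{proof}

\section{Conclusion}

The proof uses three properties of the gas: its equilibrium measure is invariant, the influence of a particle on its neighbours enters through its position only, and a pair that has collided stays in a thin cone. Since these are used along the true dynamics, we never have to classify recollisions, and the error does not grow with the time of observation.

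There are three limitations. The gain in Section \ref{sec6} is a power of $\log(1/\alpha)$, so the thermostat can only be logarithmically weaker than the collisions. The sum \eqref{sumlegs} and the cone estimate both fail in dimension two. Finally, collective coefficients such as the viscosity would require a bound on the joint influence of two added particles, which the energy identity does not supply.

\appendix
\section{The Gibbs measure and two auxiliary estimates}\label{app}

The definition of $G$ and Mecke's formula give the Georgii--Nguyen--Zessin identity \cite{NZ}:
\begin{equation}\label{GNZ}
\E\sum_{z\in\omega}\Phi(z_0,\omega\setminus\{z\},z)=\int\Phi\,dG^+ .
\end{equation}
Since $\mathsf c\le1$, all correlation functions of $\omega$ given $z_0$ are at most one. Hence, for $\varphi\ge0$,
\begin{equation}\label{dom}
\E\Big[\exp\sum_{z\in\omega}\varphi(z)\ \Big|\ z_0\Big]\le\exp\int(e^\varphi-1)\,dz .
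\end{equation}
The same bound holds for the stationary grand canonical gas without a tagged particle. Denote its expectation by $\mathsf E$. Its density $\varrho$ is at least $1-\alpha\int W\ge1/2$. If $\Phi$ is a translation-invariant functional of the tagged system, and $\Phi_i$ is its value when particle $i$ is tagged, then
\begin{equation}\label{palm}
\E\,\Phi=\varrho^{-1}\,\mathsf E\sum_{i:\,X_i(0)\in[0,1]^3}\Phi_i .
\end{equation}

The dynamics preserves the number of particles, and for a fixed number the coefficients of \eqref{sde} have bounded derivatives. The smooth functions whose derivatives grow at most polynomially form a dense invariant subspace, hence a core. On this core, $\cL$ is the sum of a skew-symmetric first order operator and $\gamma\sum_jS_{v_j}$. Approximating in the graph norm and summing over the number of particles, we find for $u=(\lambda-\cL)^{-1}f$ that
\begin{equation}\label{energy}
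\lambda\|u\|_2^2+\gamma\I^2=\operatorname{Re}\langle\bar f,u\rangle .
\end{equation}
Likewise, for smooth $\psi(z_0)$ that is bounded with its derivatives,
\begin{equation}\label{weak}
\langle\psi,f\rangle=\lambda\langle\psi,u\rangle+\langle v_0\cdot\nabla_x\psi,u\rangle+\gamma\langle\nabla_v\psi,\nabla_0u\rangle+\alpha\langle\cF\cdot\nabla_v\psi,u\rangle .
\end{equation}
By \eqref{energy}, the velocity gradients of the approximations converge in $L^2$. This justifies \eqref{cavity}, \eqref{free} and \eqref{legs} for each number of particles. The energy identity holds for $\cL^+$ as well, and for its adjoint, which is obtained by reversing all velocities.

\begin{lemma}\label{static}
If $|\ba(z_0)|\le1$, then
\[
\Big|\langle\cF\cdot\ba,u\rangle-\int K(-y)\cdot\ba\;U\,dG^+\Big|\le C\alpha\int e^{-|y|}|U|\,dG^+ .
\]
\end{lemma}

\begin{proof}
Fix $z_0$. Consider the process in which particles are born with intensity $\mathsf c\,dz$ and die at rate one, and let $\mathsf S_t$ be its semigroup. It is reversible and ergodic for $G(\cdot\,|z_0)$. Write $\partial_z$ for the change caused by adding $z$. By \eqref{GNZ}, the Dirichlet form is $\int\partial_z\varphi\,\partial_z\varphi'\,dG^+$. Reflection about $x_0$ shows that $\E[\cF|z_0]=0$. Therefore
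\[
\langle\cF\cdot\ba,u\rangle=\int\Big(\int_0^\infty\partial_z\mathsf S_t(\cF\cdot\ba)\,dt\Big)U\,dG^+ .
\]

Couple the processes started from $\omega$ and $\omega\cup\{z\}$ by sharing births and deaths whenever possible. Each discrepancy dies at rate one. New discrepancies appear at $x''$ with intensity at most $\alpha\sum W(x''-x')$, where the sum runs over the existing discrepancies $x'$. The initial discrepancy contributes exactly $K(-y)\cdot\ba$ to the time integral. All later ones contribute at most
\[
\sum_{m\ge1}\big((\alpha W)^{*m}*|K|\big)(y)\le C\alpha e^{-|y|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{disc}
Let $\mathcal N$ be a Gaussian measure on $\R^2$ with unit covariance and arbitrary mean. For $0<\sigma\le\sigma'\le1$,
\[
\int_{B(0,\sigma)}|\varphi|^2d\mathcal N\le C\sigma^2\int\Big[\log\frac{2\sigma'}\sigma\,\big(|\nabla\varphi|^2+|\varphi|^2\big)+\frac{|\varphi|^2}{\sigma'^2}\Big]d\mathcal N .
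\]
\end{lemma}

\begin{proof}
Consider first Lebesgue measure. By Poincar\'e's inequality, the averages of $\varphi$ over two consecutive dyadic annuli differ by at most $C$ times the $L^2$ norm of $\nabla\varphi$ on their union. Summing from radius $\sigma$ to radius $\sigma'$ and using Cauchy--Schwarz, we bound the average over $B(0,\sigma)$ by
\[
C\sqrt{\log(2\sigma'/\sigma)}\,\|\nabla\varphi\|_2+C\|\varphi\|_2/\sigma' .
\]
Poincar\'e's inequality on $B(0,\sigma)$ then gives the claim for Lebesgue measure. Now apply it to the product of $\varphi$ with the square root of the density of $\mathcal N$. An integration by parts shows that the Dirichlet integral of this product is at most $\int(|\nabla\varphi|^2+|\varphi|^2)d\mathcal N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BNP} G. Basile, A. Nota and M. Pulvirenti, A diffusion limit for a test particle in a random distribution of scatterers, \emph{J. Stat. Phys.} 155 (2014).
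\bibitem{BHLLO} C. Bernardin, F. Huveneers, J. L. Lebowitz, C. Liverani and S. Olla, Green--Kubo formula for weakly coupled systems with noise, \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{BCC} L. Bertini, N. Cancrini and F. Cesi, The spectral gap for a Glauber-type dynamics in a continuous gas, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38 (2002).
\bibitem{BPS} A. V. Bobylev, M. Pulvirenti and C. Saffirio, From particle systems to the Landau equation: a consistency result, \emph{Comm. Math. Phys.} 319 (2013).
\bibitem{BGS} T. Bodineau, I. Gallagher and L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, \emph{Invent. Math.} 203 (2016).
\bibitem{BLB} T. Bodineau and P. Le Bris, Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas, arXiv:2602.16440.
\bibitem{Cat} N. Catapano, The rigorous derivation of the linear Landau equation from a particle system in a weak-coupling limit, \emph{Kinet. Relat. Models} 11 (2018).
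\bibitem{DRF} W. De Roeck and J. Fr\"ohlich, Diffusion of a massive quantum particle coupled to a quasi-free thermal medium, \emph{Comm. Math. Phys.} 303 (2011).
\bibitem{Due} M. Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, \emph{Comm. Math. Phys.} 382 (2021).
\bibitem{DLB} M. Duerinckx and C. Le Bihan, Lenard--Balescu thermalization: rigorous derivation from a toy model, arXiv:2511.10778.
\bibitem{DSR} M. Duerinckx and L. Saint-Raymond, Lenard--Balescu correction to mean-field theory, \emph{Probab. Math. Phys.} 2 (2021).
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).
\bibitem{JTT} J.-F. Jabir, D. Talay and M. Toma\v sevi\'c, Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing, \emph{Electron. Commun. Probab.} 23 (2018).
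\bibitem{KLO} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in Markov Processes}, Springer, 2012.
\bibitem{KR} T. Komorowski and L. Ryzhik, Diffusion in a weakly random Hamiltonian flow, \emph{Comm. Math. Phys.} 263 (2006).
\bibitem{LB} C. Le Bihan, Long time validity of the linearized Boltzmann uncut-off and the linearized Landau equations from the Newton law, arXiv:2408.03597.
\bibitem{LT} C. Lutsko and B. T\'oth, Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit, \emph{Comm. Math. Phys.} 379 (2020).
\bibitem{NZ} X. X. Nguyen and H. Zessin, Integral and differential characterizations of the Gibbs process, \emph{Math. Nachr.} 88 (1979).
\bibitem{Spohn} H. Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.
\end{thebibliography}

\end{document}
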